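\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=80pt, bottom=90pt, left=70pt, right=70pt]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\poly}{poly}
\newcommand{\F}{\mathbf{F}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Kh}{\widehat{\mathbf{K}}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{A deterministic subexponential-time algorithm for computing the rank of a linear symbolic matrix}
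\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Edmonds' problem, which asks for the rank of a linear symbolic matrix $A = A_0 + A_1x_1 + \cdots + A_kx_k$ with commuting variables.
Deterministic polynomial-time algorithms exist for special classes, such as the $(2\times 2)$-type generic partitioned matrices of Hirai and Iwamasa, and for the noncommutative relaxation.
For a general $n \times n$ matrix, the best deterministic bound has been $2^{O(n)}$.

We give a deterministic $2^{O(n^{4/5}\log n)}\poly(k)$-time algorithm for Edmonds' problem over any field of characteristic zero, with no assumption on the matrices $A_i$.
The algorithm is a local search on substitutions, guided by a potential that counts the solutions of small polynomial systems built from the inverse of a pivot submatrix.
It is blow-up-free, and returns a maximum rank substitution by small integers.
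It also yields a deterministic subexponential-time identity test for general algebraic branching programs.
\end{abstract}

\section{Introduction}\label{sec:intro}
Bipartite matching, nonbipartite matching, linear matroid intersection, and linear matroid parity can all be written as the computation of the rank of a matrix with variables in its entries~\cite{Lov89}.
Their common generalization is {\em Edmonds' problem}~\cite{Edm67}:
compute the rank, over the rational function field, of
\begin{align}\label{eq:A}
	A = A_0 + A_1x_1 + A_2 x_2 + \cdots + A_kx_k,
\end{align}
where $A_0, A_1, \dots, A_k$ are $\mu \times \nu$ matrices over a field $\F$ and $x_1, \dots, x_k$ are commuting variables.
A random substitution solves the problem if $\F$ is large~\cite{Lov79,Sch80}.
Removing the randomness is a central open problem.
Even a deterministic algorithm with running time $2^{n^{\eps}}$ on inputs of size $n$, for every $\eps > 0$, would imply superpolynomial circuit lower bounds~\cite{KI04}.

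Progress has come mainly from restricting $A$ or relaxing the rank.
The noncommutative rank (nc-rank), an upper bound on the rank, is computable in deterministic polynomial time~\cite{GGOW20,HH21,IQS18}.
Hirai and Iwamasa~\cite{HI22} gave a combinatorial polynomial-time algorithm for a generic partitioned matrix $(A_{\alpha\beta}x_{\alpha\beta})$ with $2 \times 2$ blocks, for which the two ranks agree.
Their algorithm is {\em blow-up-free}: it only substitutes scalars for the variables.
They asked for blow-up-free algorithms for larger blocks, noting that this would lead to an algorithm for Edmonds' problem itself.
For a general $n \times n$ matrix, however, the fastest deterministic algorithms that we know of take $2^{O(n)}$ time~\cite{BLMSSS26,BP20}.
They work in the space of partial derivatives of $\det A$, whose dimension can be exponential in $n$.

This article treats Edmonds' problem in full generality, and obtains a polynomial saving in the exponent.
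Running time means the number of field operations and zero tests, unless stated otherwise.
\begin{thm}\label{thm:main}
	Let $\F$ be a field of characteristic zero.
	There is a deterministic algorithm that, given a matrix $A$ of the form~\eqref{eq:A}, computes $r := \rank A$ and a point $a \in \{0,1,\dots,r\}^k$ with $\rank A(a) = r$ in
	\begin{align*}
		2^{O(r^{4/5}\log r)} \poly(\mu,\nu,k)
	\end{align*}
	time.
	If $\F = \Q$, then the number of bit operations is $2^{O(r^{4/5}\log r)}$ times a polynomial in the input length.
\end{thm}
In particular, the running time is polynomial for $r = O((\log n/\log\log n)^{5/4})$, where $n := \max\{\mu,\nu\}$.
The theorem also has the following consequences.
\begin{cor}\label{cor:main}
	In characteristic zero, each of the following can be done deterministically in $2^{O(n^{4/5}\log n)} \poly(k)$ time, where $k$ is the number of variables.
	\begin{itemize}
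		\item[{\rm (1)}] Find a maximum rank completion of an $n \times n$ generic partitioned matrix with blocks of arbitrary sizes.
		\item[{\rm (2)}] Decide whether the rank and the nc-rank of an $n \times n$ linear symbolic matrix are equal.
		\item[{\rm (3)}] Decide whether an algebraic branching program with $n$ vertices, or an arithmetic formula with $n$ leaves, computes zero. The edges and the leaves may carry arbitrary affine-linear forms.
	\end{itemize}
\end{cor}
Here (1) is a special case of Theorem~\ref{thm:main}, and (2) follows by combining it with~\cite{IQS18}.
Statement (3) follows since such a program or formula is a determinant of size $O(n)$~\cite{Val79}.

The algorithm is of augmenting type.
Let $a$ be the current substitution, and let $M$ be a submatrix of $A$ such that $M(a)$ is a maximal nonsingular submatrix of $A(a)$.
If $\rank A(a) < \rank A$, then some minor $G$ bordering $M$ is a nonzero polynomial.
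A minimal set $T$ of variables that must be changed to make $G$ nonzero plays the role of an augmenting path.
Such a set may have as many as $n$ elements, where $n$ is the size of the minor, and so it cannot be found by enumeration.
Instead, we move $a$ until every such $T$ is small.

The key notion is that of a {\em locally optimal configuration}.
For each set $S$ of at most $N = O(n^{4/5})$ variables, we free the variables in $S$ and impose $|S|$ linear equations on them and on the entries of $M^{-1}$.
Let $V_S$ be the number of solutions.
We maximize, by local search, the sum of the numbers $V_S$ and of certain discriminant degrees.
At a local optimum, the poles of $M^{-1}$ persist without getting worse under every perturbation of $a$, up to order $N$.
A Neumann series extends this control to order $n$, at the cost of a factor $K = O(n/N)$.
Counting the zeros and poles of a rational function on a curve then gives $V_S \geq |S|!/K^{|S|}$ for $S \subseteq T$.
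On the other hand, the geometry of matrix inversion gives $V_S \leq (O(n)/\sqrt{|S|})^{|S|}$.
The two bounds are incompatible if $|T| \geq N$.

\paragraph{Related work.}
Local search on substitutions goes back to Geelen's algorithms for matrix completion and matching~\cite{Gee99,Gee00}.
Bl\"aser, Jindal, and Pandey~\cite{BJP18} showed that changing $O(1/\eps)$ variables at a time gives a $(1-\eps)$-approximation of the rank of a general matrix.
For exact computation, their neighborhoods must involve a linear number of variables.
Other polynomial-time solvable classes are described in~\cite{IKQS15,Lov89}.
The observation that a minimal set $T$ makes $G$ divisible by a long monomial is the starting point of the identity tests of Shpilka and Volkovich~\cite{SV15}.

Sheshadri~\cite{She26} and Kumar and Volk~\cite{KV26} recently proved quadratic lower bounds on determinantal complexity.
The approach is to count the solutions of a polynomial system, and to bound the count by the multihomogeneous B\'ezout theorem after introducing kernel vectors as unknowns.
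Our upper bound on $V_S$ applies this technique to kernels of any dimension.
The quantities being bounded are the multidegrees of matrix inversion, which are studied in algebraic statistics together with their expression in terms of boundary strata~\cite{MMMSV20,SU10}.
The lower bound on $V_S$ at a local optimum, and its use in an algorithm, are the new ingredients.

\paragraph{Organization.}
Section~\ref{sec:config} defines locally optimal configurations and states the characterization of nonsingularity that they provide.
Section~\ref{sec:algorithm} shows how to find one, and derives Theorem~\ref{thm:main}.
Section~\ref{sec:count} proves the two bounds on $V_S$ on which the characterization rests.
Section~\ref{sec:discussion} contains concluding remarks, including the bit-complexity.

\section{Locally optimal configuration}\label{sec:config}
This section introduces the potential of our local search and states its main property.

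\subsection{Notations}\label{subsec:notations}
Let $[m] := \{1,2,\dots,m\}$, and let $\mathbf{1}_j$ be the $j$-th unit vector.
All fields have characteristic zero, and $\overline{\K}$ is the algebraic closure of $\K$.
For $S \subseteq [m]$, let $\K^S$ be the space of vectors in $\K^m$ that vanish outside $S$.
An affine space $a + \K^S$ is called a {\em slice}.
Recall that a nonzero polynomial of degree at most $d$ in $m$ variables does not vanish identically on $\{0,1,\dots,d\}^m$.

For an indeterminate $\zeta$, let $\Kh := \bigcup_{q \geq 1} \overline{\K}((\zeta^{-1/q}))$ be the field of Puiseux series at $\zeta = \infty$.
It is algebraically closed and contains $\K(\zeta)$.
For $f \in \Kh$, we denote by $\deg_\zeta f$ the largest exponent of $\zeta$ in $f$.

Consider a system of $j$ rational equations in $j$ unknowns over $\K$.
A solution is {\em regular} if the denominators do not vanish and the Jacobian matrix is nonsingular there.
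There are finitely many regular solutions, and they are algebraic over $\K$, in whichever extension field they are sought.
Suppose that the system depends polynomially on parameters $\xi$, and that $p$ is a regular solution at $\xi = 0$.
By Hensel's lemma, there is a unique solution $p(\xi)$ in formal power series with $p(0) = p$.
It is again regular, and is called the {\em lift} of $p$.
By uniqueness, lifting commutes with substitutions such as $\xi = \eps w$.

Until the proof of Theorem~\ref{thm:main}, we fix an $n \times n$ matrix
\begin{align}\label{eq:B}
	B = \begin{pmatrix} M & b \\ b'^{\top} & b_0 \end{pmatrix}
\end{align}
whose entries are affine-linear forms in $x_1, \dots, x_m$ over $\F$.
Here $n \geq 2$, $m \leq n^2$, and $M$ is a nonsingular $(n-1)\times(n-1)$ matrix.
Let
\begin{align*}
	\Delta := \det M, \qquad G := \det B, \qquad N := \lceil 13 n^{4/5} \rceil.
\end{align*}
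Note that $G/\Delta = b_0 - b'^\top M^{-1} b$.
Let $\varphi_1, \dots, \varphi_L$ be the list consisting of the variables $x_1, \dots, x_m$ and the entries of $M^{-1}$.
We call these rational functions the {\em generators}.
For a scalar $\alpha$, let
\begin{align*}
	h_\alpha := \alpha \varphi_1 + \alpha^2 \varphi_2 + \cdots + \alpha^L \varphi_L.
\end{align*}
The denominator of each of these functions is always taken to be $\Delta$.

\subsection{Definition and characterization}\label{subsec:def}
A {\em configuration} over a field $\K \supseteq \F$ is a triple $\sigma = (a,s,t) \in \K^m \times \K^N \times \K^N$ with $\Delta(a) \neq 0$.
For $S \subseteq [m]$ with $j := |S| \leq N$, consider the system
\begin{align}\label{eq:system}
	h_{s_l}(x) = t_l \quad (l \in [j]), \qquad x_i = a_i \quad (i \notin S)
\end{align}
in the $j$ unknowns $x_i$ $(i \in S)$.
Let $V_S(\sigma)$ be the number of its regular solutions in $\overline{\K}$.
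In particular, $V_\emptyset(\sigma) = 1$.
Multiplying the equations by $\Delta$ and applying B\'ezout's theorem gives $V_S(\sigma) \leq n^j$.

Suppose that $S \neq \emptyset$, and replace $t_j$ in~\eqref{eq:system} with the indeterminate $\zeta$.
A regular solution in $\Kh$ of the resulting system is called a {\em branch} of $(\sigma, S)$.
For a generator $\varphi$, let $P_{S,\varphi}(\sigma) \in \K[Z,\zeta]$ be the polynomial, unique up to a scalar, such that
\begin{itemize}
	\item its roots in $Z$ are the values $\varphi(p)$ at the branches $p$, each root being simple, and
	\item it has no nonconstant factor in $\K[\zeta]$.
\end{itemize}
Write $P$ for this polynomial and $d$ for its total degree.
Let $R \in \K[\zeta]$ be the resultant of $P$ and $\partial P/\partial Z$, regarded as polynomials in $Z$ of formal degrees $d$ and $d-1$.
If $d = 0$, let $R := 0$.
With the convention that the zero polynomial has degree $-1$, define
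\begin{align*}
	W_{S,\varphi}(\sigma) := d^3 + 1 + \deg R.
\end{align*}
Since $\deg R \leq d(d-1)$, comparing values of $W_{S,\varphi}$ amounts to comparing the pairs $(d, \deg R)$ lexicographically.
The {\em potential} of $\sigma$ is
\begin{align*}
	\Theta(\sigma) := \sum_{1 \leq |S| \leq N} \Bigl( V_S(\sigma) + \sum_{i=1}^L W_{S,\varphi_i}(\sigma) \Bigr).
\end{align*}
We refer to the numbers $V_S$ and $W_{S,\varphi}$ as the {\em terms}.
They do not change under field extensions.

Next we define the neighborhood of a configuration.
Let
\begin{align*}
	\calD &:= \{ w \in \Z_{\geq 0}^m \mid w_1 + \cdots + w_m \leq N \},\\
	\calE &:= \bigl\{ (u, u^{n+1}, u^{(n+1)^2}, \dots, u^{(n+1)^{N-1}}) \bigm| u \in [(n+1)^{2N}] \bigr\}.
\end{align*}
A {\em move} is a triple $(j,w,v) \in [N] \times \calD \times \calE$.
There are $n^{O(N)}$ moves.
A move defines the four-parameter family
\begin{align}\label{eq:move}
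	\sigma(y) := (a + y_1 w,\ s + y_2 \mathbf{1}_j,\ t + y_3 v + y_4 \mathbf{1}_j).
\end{align}
A configuration $\sigma$ over $\F$ is {\em locally optimal} if $\Theta(\sigma(y)) \leq \Theta(\sigma)$ for every move and every $y \in \F^4$ with $\Delta(a + y_1 w) \neq 0$.
The potential depends on $M$ only, and not on the border of $B$.
Nevertheless, it controls $G$.
\begin{thm}\label{thm:chara}
	Let $(a,s,t)$ be a locally optimal configuration.
	Then $G \neq 0$ if and only if $G$ does not vanish identically on some slice $a + \F^T$ with $|T| < N$.
\end{thm}

Theorem~\ref{thm:chara} follows from two estimates, which are proved in Sections~\ref{subsec:lower} and~\ref{subsec:upper}.
Call $T \subseteq [m]$ an {\em augmenting set} for $a$ if it is inclusion-minimal among the sets such that $G$ does not vanish identically on $a + \F^T$.
By minimality, the restriction of $G$ to this slice is divisible by $\prod_{i \in T}(x_i - a_i)$.
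In particular, $|T| \leq n$.
Let
\begin{align*}
	K := 3 + 2 \lfloor n/(N+1) \rfloor.
\end{align*}
\begin{prop}\label{prop:lower}
	Let $\sigma = (a,s,t)$ be locally optimal, and let $T$ be an augmenting set for $a$.
	Then every $S \subseteq T$ with $1 \leq |S| \leq N$ satisfies
	\begin{align*}
		K \cdot V_S(\sigma) \geq \sum_{i \in S} V_{S \setminus \{i\}}(\sigma).
	\end{align*}
\end{prop}
\begin{prop}\label{prop:upper}
	For every configuration $\sigma$ and every $S$ with $1 \leq j := |S| \leq N$,
	\begin{align*}
		V_S(\sigma) \leq \left( \frac{22(n+j)}{\sqrt{j}} \right)^j.
	\end{align*}
\end{prop}
\begin{proof}[Proof of Theorem~\ref{thm:chara}]
	The if part is trivial.
	If $G \neq 0$, then there is an augmenting set $T$.
	Suppose that $|T| \geq N$.
	Then $N \leq n$, and hence $K \leq 5n/N$.
	By Proposition~\ref{prop:lower} and induction from $V_\emptyset = 1$, we have $V_S \geq |S|!/K^{|S|}$ for all $S \subseteq T$ with $|S| \leq N$.
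	For $|S| = N$, Proposition~\ref{prop:upper} and $N! \geq (N/e)^N$ give
	\begin{align*}
		\frac{N^2}{5en} \leq \frac{N}{eK} \leq V_S^{1/N} \leq \frac{44n}{\sqrt{N}}.
	\end{align*}
	Thus $N^{5/2} \leq 220 e n^2 < 600 n^2$.
	This contradicts $N^{5/2} \geq 13^{5/2} n^2 > 609 n^2$.
\end{proof}

\section{Finding a locally optimal configuration}\label{sec:algorithm}
The goal of this section is the following theorem, from which we derive Theorem~\ref{thm:main}.
\begin{thm}\label{thm:finding}
	Given $a \in \F^m$ with $\Delta(a) \neq 0$, we can find a locally optimal configuration in $n^{O(N)}$ time.
\end{thm}

\subsection{Semicontinuity}
We first show that specializing a parameter cannot increase any term.
\begin{lem}\label{lem:semicont}
	Let $\sigma(\eps)$ be a triple with entries in $\K[\eps]$ such that $\sigma(0)$ is a configuration over $\K$.
	Regard $\sigma(\eps)$ as a configuration over $\K(\eps)$.
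	\begin{itemize}
		\item[{\rm (1)}] Each term of $\sigma(0)$ is at most the corresponding term of $\sigma(\eps)$.
		\item[{\rm (2)}] Scale $P := P_{S,\varphi}(\sigma(\eps))$ so that it belongs to $\K[\eps,Z,\zeta]$ and is not divisible by $\eps$, and let $R$ be its resultant.
		If $W_{S,\varphi}(\sigma(0)) = W_{S,\varphi}(\sigma(\eps))$, then $P|_{\eps=0}$ is a nonzero scalar multiple of $P_{S,\varphi}(\sigma(0))$.
		Moreover, setting $\eps = 0$ changes neither the total degree of $P$ in $(Z,\zeta)$ nor the degree of $R$ in $\zeta$.
	\end{itemize}
\end{lem}
\begin{proof}
	Distinct regular solutions at $\eps = 0$ have distinct lifts.
	This proves (1) for $V_S$.

	Let $p$ be a branch of $(\sigma(0),S)$, and let $p(\eps)$ be its lift, which has entries in $\Kh[[\eps]]$.
	Then $P$ vanishes at $Z = \varphi(p(\eps))$.
	Hence the nonzero polynomial $P|_{\eps=0}$ vanishes at $Z = \varphi(p)$.
	By Gauss's lemma, $P^0 := P_{S,\varphi}(\sigma(0))$ divides $P|_{\eps=0}$.
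	So the total degree of $P^0$ is at most that of $P$.
	If the two are equal, then $P|_{\eps=0}$ is a scalar multiple of $P^0$.
	In that case the resultant of $P^0$ is a scalar multiple of $R|_{\eps=0}$, and its degree is at most $\deg_\zeta R$.
	This proves (1) for $W_{S,\varphi}$, and also (2).
\end{proof}
By treating one parameter at a time, (1) extends to any specialization of several parameters.

\subsection{Evaluating the potential}
The next lemma uses the perturbation method of elimination theory; see, e.g., Canny~\cite{Can90}.
We include a proof since we need its behavior in families.
\begin{lem}\label{lem:eval}
	Let $\sigma$ be a configuration over $\F$.
	\begin{itemize}
		\item[{\rm (1)}] $\Theta(\sigma)$ is at most $n^{O(N)}$, and can be computed in $n^{O(N)}$ time.
		\item[{\rm (2)}] For each move, there is a nonzero polynomial $\Omega \in \F[y]$ of degree $n^{O(N)}$ with the following property.
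		If $y^0 \in \F^4$ and $\Omega(y^0) \neq 0$, then $\sigma(y^0)$ is a configuration, and its terms are equal to those of the configuration $\sigma(y)$ over $\F(y)$.
	\end{itemize}
\end{lem}
\begin{proof}
	(1).
	Fix $S$ and $\varphi$, and let $j := |S|$.
	We treat the system~\eqref{eq:system} and its variant with $\zeta$ simultaneously.
	Let $\K$ be $\F$ or $\F(\zeta)$ accordingly.
	Let $z_1, \dots, z_j$ be the coordinates of the slice, and let $z_0$ be a new variable.
	Define
	\begin{align*}
		f_l := \Delta \cdot (h_{s_l} - t_l) \quad (l \in [j]), \qquad
		J := \det \left( \frac{\partial f_l}{\partial z_{l'}} \right)_{l,l' \in [j]}, \qquad
		f_0 := z_0 \Delta J - 1.
	\end{align*}
	The regular solutions of~\eqref{eq:system} correspond to the solutions of $f_0 = f_1 = \cdots = f_j = 0$, and all of the latter are regular.
	On these solutions $1/\Delta = z_0 J$, and so $\varphi$ agrees with a polynomial $\psi(z)$.
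	The polynomials $f_l$ and $\psi$ have degree less than $q := (N+1)n+1$.

	For an indeterminate $\lambda$, consider the perturbed system
	\begin{align}\label{eq:perturbed}
		z_l^q = \lambda f_l(z) \qquad (l = 0,1,\dots,j).
	\end{align}
	These equations form a Gr\"obner basis with leading monomials $z_l^q$.
	Hence the quotient algebra is free of rank $q^{j+1}$ over $\K[\lambda]$, with a basis consisting of the monomials whose exponents are all less than $q$.
	For another indeterminate $u$, let $\chi(Z,u,\lambda)$ be the characteristic polynomial of the multiplication by $\psi + \sum_{l=0}^j u^{l+1} z_l$.
	Then
	\begin{align}\label{eq:chi}
		\chi = \prod_z \Bigl( Z - \psi(z) - \sum_{l=0}^j u^{l+1} z_l \Bigr),
	\end{align}
	where $z$ ranges, with multiplicity, over the solutions of~\eqref{eq:perturbed} in Puiseux series in $\lambda^{-1}$.

	A solution that is bounded as $\lambda \to \infty$ tends to a solution of $f = 0$.
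	Conversely, by Hensel's lemma, each solution of $f = 0$ is the limit of exactly one bounded solution, which has multiplicity one.
	For an unbounded solution, the factor in~\eqref{eq:chi} has positive degree in $\lambda$, and its leading coefficient is a nonzero polynomial in $u$ alone.
	Take the leading coefficient of $\chi$ with respect to $\lambda$, and then its lowest nonzero coefficient with respect to $u$.
	The result is
	\begin{align*}
		\chi_0 = c \prod_p (Z - \varphi(p)),
	\end{align*}
	where $c \in \K \setminus \{0\}$ and $p$ ranges over the regular solutions of~\eqref{eq:system}.
	For $\K = \F$, we get $V_S(\sigma) = \deg_Z \chi_0$.
	For $\K = \F(\zeta)$, we get $P_{S,\varphi}(\sigma) = \chi_0/\gcd(\chi_0, \partial \chi_0/\partial Z)$, where the gcd is taken in $\F[Z,\zeta]$.

	Each rewriting step $z_l^q \to \lambda f_l$ lowers the degree in $z$.
	So we can tabulate the normal forms of all $n^{O(N)}$ monomials of degree at most $(j+2)q$, in increasing order of degree.
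	This gives the multiplication matrix.
	It has size $n^{O(N)}$, and its entries have degree $\poly(n)$ in $u$, $\lambda$, and $\zeta$.
	What remains is a determinant, a gcd, and a resultant of polynomials of degree $n^{O(N)}$ in at most four variables.
	There are $n^{O(N)}$ pairs $(S,\varphi)$, and (1) follows.

	(2).
	Carry out the same computation for $\sigma(y)$, with coefficients in $\F[y]$.
	All polynomials that appear have degree $n^{O(N)}$ in $y$.
	The polynomial $\chi$ commutes with the specialization $y = y^0$.
	Hence so does $\chi_0$, provided $\chi_0|_{y^0} \neq 0$.
	The term $V_S$ is therefore preserved if the leading coefficient of $\chi_0$ in $Z$ does not vanish at $y^0$.

	Consider $W_{S,\varphi}$, and let $P \in \F[y,Z,\zeta]$ be the product of the distinct irreducible factors of $\chi_0$ that involve $Z$.
	If $\chi_0|_{y^0} \neq 0$, then $P|_{y^0}$ and $\chi_0|_{y^0}$ have the same roots in $Z$.
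	The roots of $P|_{y^0}$ are simple if the leading coefficient and the discriminant of $P$ with respect to $Z$ remain nonzero.
	The coefficients $P_i \in \F[y,\zeta]$ of $P = \sum_i P_i Z^i$ are coprime in $\F(y)[\zeta]$.
	By Cramer's rule, there is an identity $\sum_i c_i P_i = \omega$ with $c_i \in \F[y,\zeta]$ and a nonzero $\omega \in \F[y]$ of degree $n^{O(N)}$.
	If $\omega(y^0) \neq 0$, then $P|_{y^0}$ has no nonconstant factor in $\F[\zeta]$.
	Under these conditions $P|_{y^0} = P_{S,\varphi}(\sigma(y^0))$ up to a scalar.
	Finally, the total degree of $P$ and the degree of $R$ are preserved if one suitable coefficient of each remains nonzero.

	Each of these conditions is guaranteed by the nonvanishing at $y^0$ of a nonzero polynomial of degree $n^{O(N)}$.
	Let $\Omega$ be the product of these polynomials over all $S$ and $\varphi$, multiplied by $\Delta(a + y_1 w)$.
\end{proof}

\begin{cor}\label{cor:generic}
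	Let $\sigma$ be locally optimal.
	For each move, the configuration $\sigma(y)$ over $\F(y)$ has the same terms as $\sigma$.
	The same holds after setting any of the parameters $y_1, \dots, y_4$ to zero.
\end{cor}
\begin{proof}
	By Lemma~\ref{lem:semicont}, each term of $\sigma(y)$ is at least that of $\sigma$.
	By Lemma~\ref{lem:eval}~(2) and the local optimality, $\Theta(\sigma(y)) \leq \Theta(\sigma)$.
	Hence all terms are equal.
	The terms of a partial specialization lie between those of $\sigma$ and those of $\sigma(y)$.
\end{proof}

\subsection{Algorithm}
\begin{proof}[Proof of Theorem~\ref{thm:finding}]
	Fix an integer $U = n^{O(N)}$ that bounds the degree of $\Omega$ in Lemma~\ref{lem:eval}~(2).
	Start with $\sigma := (a,0,0)$.
	While there are a move and a point $y^0 \in \{0,1,\dots,U\}^4$ such that $\sigma(y^0)$ is a configuration with $\Theta(\sigma(y^0)) > \Theta(\sigma)$, replace $\sigma$ with $\sigma(y^0)$.
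	By Lemma~\ref{lem:eval}~(1), there are $n^{O(N)}$ iterations, and each takes $n^{O(N)}$ time.

	Consider the final configuration $\sigma$ and any move.
	Some grid point $y^0$ satisfies $\Omega(y^0) \neq 0$.
	By Lemmas~\ref{lem:semicont} and~\ref{lem:eval}~(2), it maximizes $\Theta$ over all members of the family~\eqref{eq:move} defined over $\F$.
	Since $\Theta(\sigma(y^0)) \leq \Theta(\sigma)$, the configuration $\sigma$ is locally optimal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	We maintain a point $a \in \{0,1,\dots,r\}^k$, starting with $a = 0$.
	Let $n - 1 := \rank A(a)$, and choose an $(n-1) \times (n-1)$ submatrix $M$ of $A$ with $\det M(a) \neq 0$.
	Then $\rank A > \rank A(a)$ if and only if some $n \times n$ submatrix $B$ containing $M$ is nonsingular.
	We examine the at most $\mu\nu$ such submatrices one by one.
	The case $n = 1$ is trivial, so suppose $n \geq 2$.

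	Choose $m \leq n^2$ variables whose coefficient matrices in $B$ span all the coefficient matrices of the variables in $B$.
	Fix the other variables at their values in $a$.
	This does not change the set of values of $B$, and we are in the setting of~\eqref{eq:B}.
	Find a locally optimal configuration $(a',s,t)$ by Theorem~\ref{thm:finding}.
	Evaluate $G = \det B$ at all points $a' + z$, where $z \in \{0,1,\dots,n\}^m$ has fewer than $N$ nonzero entries.
	By Theorem~\ref{thm:chara}, this finds a point at which $G$ is nonzero whenever $G \neq 0$.
	The time spent is $n^{O(N)}$.

	If every $B$ is singular, then $\rank A = \rank A(a)$, and we output $a$.
	Otherwise we have a point at which some $\det B$ is nonzero, and so $n \leq r$.
	Replace its coordinates, one at a time, with values in $\{0,1,\dots,n\}$ that keep $\det B$ nonzero.
	Take the result as the new $a$; the rank has increased.
	There are at most $r+1$ rounds, and $n \leq r+1$ in each of them.
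	This gives the stated running time.
	The bit-complexity is verified in Section~\ref{sec:discussion}.
\end{proof}

\section{Counting solutions}\label{sec:count}
It remains to prove Propositions~\ref{prop:lower} and~\ref{prop:upper}.

\subsection{Proof of Proposition~\ref{prop:lower}}\label{subsec:lower}
Fix $\sigma = (a,s,t)$, $T$, and $S$ as in the statement, and let $j := |S|$.
We construct a curve and a rational function on it.
The function has at least $\sum_{i \in S} V_{S \setminus \{i\}}$ zeros and at most $K V_S$ poles.

\subsubsection{The function}
Since $G$ does not vanish identically on $a + \F^T$, there is $w^* \in \F^{T \setminus S}$ such that $G(x + \eps w^*)$ is a nonzero polynomial in $x \in a + \F^S$ and $\eps$.
Write
\begin{align}\label{eq:leading}
	G(x + \eps w^*) = \eps^\kappa G_\kappa(x) + O(\eps^{\kappa+1}), \qquad G_\kappa \neq 0.
\end{align}
Here $\kappa \leq n$, and $G_\kappa$ is a polynomial of degree at most $n$ on the slice $a + \F^S$.
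Since $T$ is an augmenting set, $G_\kappa$ is divisible by $\prod_{i \in S}(x_i - a_i)$.
Our function is
\begin{align*}
	g := G_\kappa/\Delta.
\end{align*}

\subsubsection{The curve}
We first put $s$ and $t$ in general position.
At each regular solution $p$ of~\eqref{eq:system}, the functions $h_{s_l} - t_l$ $(l \in [j])$ are formal coordinates on the slice.
In these coordinates, the lowest homogeneous part of $G_\kappa$ is a nonzero form of degree at most $n$.
Substituting $u^{(n+1)^{l-1}}$ for the $l$-th coordinate gives a nonzero polynomial in $u$ of degree less than $(n+1)^N$.
There are at most $n^N$ solutions $p$.
Hence there is $v \in \calE$ such that none of these forms vanishes at $(v_1, \dots, v_j)$.

Let $\K := \F(y_2,y_3,y_4)$, and define a configuration over $\K$ by
\begin{align*}
	\sigma' = (a,s',t') := (a,\ s + y_2 \mathbf{1}_j,\ t + y_3 v + y_4 \mathbf{1}_j).
\end{align*}
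Applying Corollary~\ref{cor:generic} to the moves $(j,w,v)$, we obtain the following.
\begin{description}
	\item[(C1)] $V_{S'}(\sigma') = V_{S'}(\sigma)$ for every $S' \subseteq S$.
	\item[(C2)] $W_{S,\varphi}(a + \eps w, s', t') = W_{S,\varphi}(\sigma')$ for every $w \in \calD$ and every generator $\varphi$, where $\eps$ is an indeterminate.
\end{description}
By (C1), the regular solutions for $(\sigma',S)$ are exactly the lifts $p(y_2,y_3,y_4)$ of those for $(\sigma,S)$.
The choice of $v$ gives $G_\kappa(p(0,y_3,0)) \neq 0$.
Therefore:
\begin{description}
	\item[(C3)] $G_\kappa$ does not vanish at any regular solution for $(\sigma', S)$.
\end{description}

Let $\K_0 := \overline{\F(y_3)}$.
The elements $s'_l$ and $t'_l$ with $l < j$ belong to $\K_0$, whereas $s'_j$ and $t'_j$ are algebraically independent over $\K_0$.
Let $\Gamma^\circ$ be the set of points $x \in a + \K_0^S$ such that $\Delta(x) \neq 0$,
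\begin{align*}
	h_{s'_l}(x) = t'_l \qquad (l \in [j-1]),
\end{align*}
and the Jacobian matrix of these equations has rank $j-1$.
This is a smooth curve, possibly disconnected or empty.
Let $\Gamma$ be the disjoint union of the smooth projective models of its components.
Define an effective divisor on $\Gamma$ by
\begin{align*}
	D := \sum_{\pi \in \Gamma} D_\pi \cdot \pi, \qquad D_\pi := \max\{0, -\ord_\pi \varphi_1, \dots, -\ord_\pi \varphi_L\}.
\end{align*}
We extend scalars to $\overline{\K}$, and write $h := h_{s'_j}$.

\begin{lem}\label{lem:curve}
	\begin{itemize}
		\item[{\rm (1)}] $D$ is the pole divisor of $h$ on $\Gamma$, and $\deg D = V_S(\sigma)$.
		\item[{\rm (2)}] The function $g$ does not vanish identically on any component of $\Gamma$, and has no pole outside the support of $D$.
		\item[{\rm (3)}] For every generator $\varphi$, the total degree of $P_{S,\varphi}(\sigma')$ is equal to its degree in $Z$.
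	\end{itemize}
\end{lem}
\begin{proof}
	Since $s'_j$ is transcendental over $\K_0$, the leading polar terms of the generators cannot cancel in $h$.
	Hence $D$ is the pole divisor of $h$.
	On each component some $x_i$ is nonconstant, and so has a pole.
	Thus $h$ is nonconstant on each component.
	Since $t'_j$ is transcendental over $\K_0(s'_j)$, the fiber $h = t'_j$ consists of $\deg D$ distinct unramified points.
	They lie in $\Gamma^\circ$, and every component contains at least one of them.
	These points are exactly the regular solutions for $(\sigma',S)$.
	Now (1) follows from (C1), and the first part of (2) from (C3).
	The second part of (2) holds because $g = G_\kappa \det M^{-1}$ is a polynomial in the generators.

	The pole divisor of $\varphi$ is at most that of $h$.
	Hence, on each component, the minimal polynomial of $\varphi$ over $\overline{\K}(h)$ has the form $Z^d + c_1(h) Z^{d-1} + \cdots + c_d(h)$, where $c_i$ is a polynomial of degree at most $i$.
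	Up to a scalar, $P_{S,\varphi}(\sigma')$ is the product of the distinct minimal polynomials, with $h$ replaced by $\zeta$.
	This proves (3).
\end{proof}

Let $\pi$ be a point with $D_\pi > 0$.
Then $h^{-1/D_\pi}$ is a formal local parameter at $\pi$.
Expanding the coordinates in this parameter and writing $\zeta$ for $h$, we obtain a branch $p$ of $(\sigma',S)$.
It satisfies
\begin{align}\label{eq:branch}
	\deg_\zeta f(p) = -\frac{\ord_\pi f}{D_\pi}
\end{align}
for every rational function $f$ on $\Gamma$.

\subsubsection{Perturbing a branch}
Call an element of $\Kh$ {\em moderate} if its degree in $\zeta$ is at most one.
By~\eqref{eq:branch}, the generators take moderate values at $p$.
We show that this property survives a perturbation of $a$, up to order $N$.
We use the following form of the Abhyankar--Jung theorem.
\begin{thm}[\cite{Abh55}; see also~\cite{PR12}]\label{thm:AJ}
	Let $Q \in \overline{\K}[[\eps,\delta]][Y]$ be a monic polynomial whose discriminant is a power of $\delta$ times a unit.
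	Then, for some positive integer $q$, all roots of $Q$ belong to $\overline{\K}[[\eps,\delta^{1/q}]]$.
\end{thm}

For $\xi = (\xi_1, \dots, \xi_m)$, let $p(\xi) \in \Kh[[\xi]]^m$ be the lift of the branch $p$ to the configuration $(a + \xi, s', t')$.
Note that $p(\xi)_i = a_i + \xi_i$ for $i \notin S$.
\begin{lem}\label{lem:moderate}
	For every generator $\varphi$, the coefficients in $\varphi(p(\xi))$ of the monomials of degree at most $N$ are moderate.
\end{lem}
\begin{proof}
	We first show that, for $w \in \calD$, {\em all} coefficients of $\varphi(p(\eps w)) \in \Kh[[\eps]]$ are moderate.
	Let $P := P_{S,\varphi}(a + \eps w, s', t')$, scaled as in Lemma~\ref{lem:semicont}~(2).
	Let $d$ be its total degree in $(Z,\zeta)$, and $R$ its resultant.
	By (C2), Lemma~\ref{lem:semicont}~(2), and Lemma~\ref{lem:curve}~(3), the coefficient $c(\eps)$ of $Z^d$ in $P$ satisfies $c(0) \neq 0$.
	Moreover, $P|_{\eps=0}$ has simple roots, and so $R|_{\eps=0} \neq 0$.
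	By Lemma~\ref{lem:semicont}~(2) again, the leading coefficient of $R$ in $\zeta$ does not vanish at $\eps = 0$.

	Put $\delta := \zeta^{-1}$ and
	\begin{align*}
		Q(Y) := c(\eps)^{-1} \delta^d P(Y/\delta,\ 1/\delta).
	\end{align*}
	This is a monic polynomial over $\overline{\K}[[\eps,\delta]]$.
	Up to a unit, its discriminant is $\delta^{d(d-1)} R(1/\delta)$, which is $\delta^{d(d-1) - \deg R}$ times a unit.
	By Theorem~\ref{thm:AJ}, $Q$ splits into linear factors over $\overline{\K}[[\eps,\delta^{1/q}]]$, a subring of the domain $\Kh[[\eps]]$.
	The series $\delta \cdot \varphi(p(\eps w))$ is a root of $Q$ in this domain.
	Hence it belongs to $\overline{\K}[[\eps,\delta^{1/q}]]$, as required.

	Now let $f_i(\xi)$ be the homogeneous part of degree $i \leq N$ of $\varphi(p(\xi))$.
	The value $f_i(w)$ is the coefficient of $\eps^i$ in $\varphi(p(\eps w))$.
	So it is moderate for every $w \in \calD$.
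	By Newton interpolation, a polynomial of degree at most $N$ is determined by its values on $\calD$, and its coefficients are $\Q$-linear combinations of these values.
	Hence the coefficients of $f_i$ are moderate.
\end{proof}

The direction $w^*$ need not belong to $\calD$, and the order $\kappa$ may far exceed $N$.
The next lemma bridges this gap.
It uses the fact that an approximate inverse of a matrix can be corrected by a Neumann series.
\begin{lem}\label{lem:neumann}
	$\deg_\zeta g(p) \leq K$.
\end{lem}
\begin{proof}
	Let $x^*$ and $C^*$ be the truncations of $p(\eps w^*)$ and $M(p(\eps w^*))^{-1}$, respectively, modulo $\eps^{N+1}$.
	By Lemma~\ref{lem:moderate}, their entries are polynomials in $\eps$ with moderate coefficients.
	The same is true of $M(x^*)$, $b(x^*)$, $b'(x^*)$, and $b_0(x^*)$, since these are affine-linear in $x^*$.
	We have
	\begin{align*}
		M(x^*) C^* = I - \eps^{N+1} E,
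	\end{align*}
	where the entries of $E$ are polynomials in $\eps$ whose coefficients have degree at most two in $\zeta$.
	Hence $M(x^*)^{-1} = C^* \sum_{l \geq 0} \eps^{l(N+1)} E^l$, and
	\begin{align}\label{eq:neumann}
		\frac{G(x^*)}{\Delta(x^*)} = b_0(x^*) - \sum_{l \geq 0} \eps^{l(N+1)}\, b'(x^*)^\top C^* E^l\, b(x^*).
	\end{align}
	Only the indices $l \leq \kappa/(N+1)$ contribute to the coefficient of $\eps^\kappa$.
	This coefficient therefore has degree at most $3 + 2\lfloor \kappa/(N+1) \rfloor \leq K$ in $\zeta$.

	The truncation does not affect the coordinates outside $S$.
	Thus $x^* = x(\eps) + \eps w^*$, where $x(\eps)$ agrees with $a$ outside $S$ and $x(0) = p$.
	By~\eqref{eq:leading}, the coefficient of $\eps^\kappa$ on the left-hand side of~\eqref{eq:neumann} is $G_\kappa(p)/\Delta(p) = g(p)$.
\end{proof}

\subsubsection{Zeros and poles}
By Lemma~\ref{lem:neumann} and~\eqref{eq:branch}, we have $-\ord_\pi g \leq K D_\pi$ at every point $\pi$ in the support of $D$.
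By Lemma~\ref{lem:curve}, $g$ has no other pole, and is nonzero on every component.
Hence the number of zeros of $g$ on $\Gamma$, counted with multiplicity, is at most $K \deg D = K V_S(\sigma)$.

For $i \in S$, the system~\eqref{eq:system} for $(\sigma', S \setminus \{i\})$ consists of the equations of $\Gamma^\circ$ together with $x_i = a_i$.
Each of its regular solutions is thus a point of $\Gamma^\circ$ at which $x_i - a_i$ vanishes.
By (C1), there are $V_{S \setminus \{i\}}(\sigma)$ of them.
On $\Gamma^\circ$, the function $g$ is the product of $\prod_{i \in S}(x_i - a_i)$ and a regular function.
So $g$ has at least $\sum_{i \in S} V_{S \setminus \{i\}}(\sigma)$ zeros, counted with multiplicity.
This proves Proposition~\ref{prop:lower}.

\subsection{Proof of Proposition~\ref{prop:upper}}\label{subsec:upper}
Let $d := n + j$ and $z := (x_i - a_i)_{i \in S}$.
Consider the $d \times d$ block-diagonal matrix
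\begin{align*}
	X(z) := M \oplus \begin{pmatrix} 1 & -z^\top \\ 0 & I_j \end{pmatrix}
\end{align*}
on the slice.
The entries of $X(z)^{-1}$ include $1$, the coordinates of $z$, and the entries of $M^{-1}$.
Hence~\eqref{eq:system} consists of $j$ homogeneous linear equations in the entries of $X(z)^{-1}$.
Since regular solutions have lifts, their number does not decrease if we replace the affine-linear matrix $X(z)$ and the $j$ equations with generic ones.

We work over an algebraically closed field.
Let $\calG \subseteq \PP^{d^2-1} \times \PP^{d^2-1}$ be the closure of the set of pairs $([X],[X^{-1}])$.
It is irreducible of dimension $d^2 - 1$.
Let $H_1$ and $H_2$ be the hyperplane classes of the two factors, and let
\begin{align*}
	\gamma_j := \calG \cdot H_1^{d^2-1-j} H_2^j.
\end{align*}
The above argument shows that $V_S(\sigma) \leq \gamma_j$.

\subsubsection{The boundary of $\calG$}
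On $\calG$ we have $XY = YX = \tau I$, where $\tau := \operatorname{tr}(XY)/d$ is a form of bidegree $(1,1)$.
The zero set of $\tau$ is contained in $\{XY = YX = 0\}$.
In the latter set, the pairs with $\rank X = \rho$ and $\rank Y = c$ form a stratum of dimension
\begin{align*}
	\rho(2d - \rho) + c(2(d-\rho) - c) - 2 = d^2 - 2 - (d - \rho - c)^2.
\end{align*}
Hence every component of the divisor of $\tau$ is the closure of one of the strata
\begin{align*}
	\calS_c := \{ ([X],[Y]) \mid XY = YX = 0,\ \rank X = d - c,\ \rank Y = c \} \qquad (1 \leq c \leq d-1).
\end{align*}

We claim that each of them has multiplicity one.
Partition $X$ and $Y$ into blocks of sizes $d - c$ and $c$.
The open set on which $X_{11}$ and $Y_{22}$ are nonsingular meets the irreducible stratum $\calS_c$.
On this set, $XY = YX = \tau I$ gives
\begin{align*}
	Y_{12} &= -X_{11}^{-1} X_{12} Y_{22}, & Y_{21} &= -Y_{22} X_{21} X_{11}^{-1},\\
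	X_{22} &= X_{21} X_{11}^{-1} X_{12} + \tau Y_{22}^{-1}, & Y_{11} &= X_{11}^{-1}(\tau I - X_{12} Y_{21}).
\end{align*}
The affine cone over $\calG$ has dimension $d^2 + 1$.
So $\tau$ and the $d^2$ entries of $X_{11}, X_{12}, X_{21}, Y_{22}$ are coordinates on it.
In particular, $\tau$ vanishes to order one along $\calS_c$, as claimed.

Intersecting the divisor of $\tau$ with $H_1^{d^2-1-j} H_2^{j-1}$, we obtain
\begin{align}\label{eq:boundary}
	\gamma_j \leq \gamma_j + \gamma_{j-1} = \sum_c \beta_c,
	\qquad \beta_c := \overline{\calS_c} \cdot H_1^{d^2-1-j} H_2^{j-1}.
\end{align}
By Bertini's theorem, $\beta_c$ is the number of points of $\calS_c$ such that $[X]$ lies in a generic linear subspace $\PP^j$ and $Y$ satisfies $j - 1$ generic linear equations.
The matrices of corank $c$ have codimension $c^2$.
Therefore $\beta_c = 0$ for $c > \sqrt{j}$.

\subsubsection{A B\'ezout bound}
By genericity, at each of these $\beta_c$ points the first $c$ rows of $Y$ are linearly independent.
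Thus we can write uniquely
\begin{align*}
	Y = \begin{pmatrix} I_c \\ Y' \end{pmatrix} Y'',
\end{align*}
where $Y'$ is a $(d-c) \times c$ matrix and $Y''$ is a $c \times d$ matrix of rank $c$.
Regard $([X], Y', [Y''])$ as a point of $\PP^j \times \PP^{c(d-c)} \times \PP^{cd-1}$, with hyperplane classes $H, H', H''$.
It satisfies the following equations:
\begin{itemize}
	\item the $cd$ equations $X \binom{I_c}{Y'} = 0$, of class $H + H'$;
	\item the $c(d-c)$ equations saying that the last $d - c$ columns of $Y''X$ vanish, of class $H + H''$;
	\item the $j - 1$ linear equations on $Y$, of class $H' + H''$.
\end{itemize}
The number of equations is equal to the dimension of the ambient space.
The first two groups together imply $Y''X = 0$.
Hence the solutions for which $Y'$ is finite, $\rank Y'' = c$, and $\rank X \geq d - c$ are exactly our $\beta_c$ points.
These conditions are open, and so the points are isolated solutions.

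By the multihomogeneous B\'ezout theorem~\cite{MS87}, the number of isolated solutions is at most the coefficient of $H^j H'^{\,c(d-c)} H''^{\,cd-1}$ in
\begin{align*}
	(H + H')^{cd} (H + H'')^{c(d-c)} (H' + H'')^{j-1}.
\end{align*}
A term contributing to this coefficient is determined by the $j$ factors from which $H$ is taken, together with the choices in the last $j-1$ factors.
For $c \leq \sqrt{j}$ we thus get
\begin{align*}
	\beta_c \leq \binom{2cd}{j} 2^{j-1} \leq \left( \frac{4ecd}{j} \right)^j \leq \left( \frac{4ed}{\sqrt{j}} \right)^j.
\end{align*}
The sum in~\eqref{eq:boundary} has at most $\sqrt{j} \leq 2^j$ nonzero summands, and $8e < 22$.
Hence $\gamma_j \leq (22d/\sqrt{j})^j$, which proves Proposition~\ref{prop:upper}.

\section{Concluding remarks}\label{sec:discussion}
We have given a deterministic subexponential-time algorithm for Edmonds' problem on arbitrary linear symbolic matrices in characteristic zero.
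We close with the bit-complexity and with the limits of the result.

\paragraph{Bit-complexity.}
Let $\F = \Q$.
After clearing denominators, we may assume that the input is integral.
Each call of Theorem~\ref{thm:finding} starts from a configuration with entries in $\{0,1,\dots,r\}$.
Each of the $n^{O(N)}$ updates~\eqref{eq:move} {\em adds} integers of bit-length $n^{O(N)}$ to the entries.
So all configurations have bit-length $n^{O(N)}$.

In Lemma~\ref{lem:eval}, a normal form is obtained through $\poly(n)$ levels of rewriting.
Hence the coefficients of the multiplication matrix have bit-length polynomial in $n$ and in the bit-lengths of $B$ and $\sigma$.
Determinants, gcds, and resultants of integer polynomials in a bounded number of variables are computable in time polynomial in their dense size.
Finally, the substitution is reset to small integers after each augmentation.
This proves the last sentence of Theorem~\ref{thm:main}.
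The fields $\overline{\K}$ and $\Kh$ appear only in the analysis.

\paragraph{On the exponent.}
The exponent $4/5$ comes from comparing $N/K$ with $n/\sqrt{N}$, where $K = O(n/N)$.
The factor $K$ is the cost of passing from order $N$ to order $n$ in Lemma~\ref{lem:neumann}.
The quantity $n/\sqrt{N}$ arises since an $N$-dimensional generic slice contains matrices of corank up to $\sqrt{N}$.
A better estimate at either place would lower the exponent.
Theorem~\ref{thm:main} does not reach the regime $2^{n^{o(1)}}$ in which circuit lower bounds follow by~\cite{KI04}, and polynomial-time solvability remains open.

\paragraph{Positive characteristic and hitting sets.}
The algorithm of~\cite{HI22} works over every field, whereas our analysis needs characteristic zero.
Theorem~\ref{thm:AJ} fails in characteristic $p$, as the polynomial $Y^p - \delta Y - \eps$ shows.
We do not know whether Theorem~\ref{thm:main} holds over finite fields.
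Also, the algorithm uses the entries of $M^{-1}$, and not only the values of $\det A$.
It therefore does not produce a hitting set.
Constructing an explicit hitting set of size $2^{n^{1-\Omega(1)}}$ for all $n \times n$ symbolic determinants is a natural next question.

\end{document}
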